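\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\ov#1{\overline{#1}}
\def\lr#1{\langle#1\rangle}
\def\lra{\longrightarrow}
\def\Hilb{\mathrm{Hilb}}
\def\Spec{\mathrm{Spec}\,}
\def\dv{\mathrm{div}\,}
\def\ev{\mathrm{ev}}
\def\pf{\medskip\noindent{\it Proof:} }
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{Enumeration of Higher-Genus Curves in Projective Spaces\\
Depends on the Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
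\noindent
We show that the number of smooth genus-$g$ curves of large degree that meet
general linear subspaces of~$\P^n$, $n\ge3$, depends on the characteristic of the
ground field, even when the curves are counted with multiplicities.
For each~$g$ the set of exceptional primes is finite, but it contains every prime up to
$\exp(g^{1/6}/1000)$.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the oldest problems in algebraic geometry asks for the number of curves of
genus~$g$ and degree~$d$ in~$\P^n$ that meet a collection of general linear subspaces.
It is solved for $g=0$ in~\cite{KM,RT}, for $g=1$ in~\cite{V1},
and for $n=2$ in~\cite{CH}.
Low-genus curves with a fixed complex structure, and the closely related
one-nodal rational curves, are counted in~\cite{P,I,Z1,Z2}.
These answers are assembled from intersection numbers and from
boundary terms indexed by combinatorial data.
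One may hope for an answer of the same kind in every genus, at least in large degree,
where the curves to be counted form a smooth irreducible family in every characteristic.
We show that no such answer can be insensitive to the ground field.

Suppose $n\ge3$ and $d\ge g+3$.
A smooth connected curve $C\subset\P^n$ is {\it nonspecial} if $H^1(\cO_C(1))=0$;
this is automatic if $d\ge2g-1$.
Let $\mu=(\mu_1,\ldots,\mu_N)$ be a tuple of general linear subspaces of~$\P^n$,
of codimensions $c_l\ge2$, such that
\begin{equation}\label{dim_e}
\sum_{l=1}^N(c_l-1)=D(g,d)\equiv(n+1)d+(n-3)(1-g).
\end{equation}
Over an algebraically closed field of characteristic $p\ge0$, denote by $E_{g,d}(\mu;p)$
the number of nonspecial genus-$g$ degree-$d$ curves that meet every~$\mu_l$,
counted with multiplicities.
More precisely, this is the length of the finite scheme of tuples $(C,y_1,\ldots,y_N)$
with $y_l\in C\cap\mu_l$.
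It depends only on $n$, $g$, $d$, $p$, and the codimensions.
If $p=0$, all multiplicities are one.

\begin{thm}\label{main_thm}
Let $p$ be a prime and $\Theta_p=(1000\log p)^6$. Suppose
$$n\ge3,\qquad g\ge\Theta_p,\qquad d\ge g+2(n+2)\Theta_p^2.$$
If $n=3$, let $\mu$ be any tuple of general points and lines satisfying~\eqref{dim_e}.
If $n\ge4$, let $\mu$ consist of $D(g,d)$ general subspaces of codimension two. Then
$$E_{g,d}(\mu;p)<E_{g,d}(\mu;0).$$
\end{thm}

\begin{thm}\label{fin_thm}
For every $g\ge0$ there is a positive integer $M(g)$ such that
$$E_{g,d}(\mu;p)=E_{g,d}(\mu;0)$$
for all primes $p$ not dividing $M(g)$, all $n\ge3$, all $d\ge g+3$,
and all~$\mu$ satisfying~\eqref{dim_e}.
\end{thm}

For example, fix a prime~$p$ and a sufficiently large genus~$g$.
For every $d\ge2g-1$, fewer smooth genus-$g$ degree-$d$ space curves
pass through $2d$ general points in characteristic~$p$ than over~$\mathbb{C}$.
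The point of Theorem~\ref{fin_thm} is its uniformity in $n$ and~$d$;
for a single enumerative problem it would follow from generic flatness.

The discrepancy in Theorem~\ref{main_thm} is not caused by inseparability.
In characteristic two, 51 conics are tangent to five general conics~\cite{Vn},
but with multiplicities there are still $64\cdot51=3264$ of them.
In our case solutions are lost, because they degenerate to reducible curves modulo~$p$.
Nor is the discrepancy confined to primes that are small relative to the curves.
With $n$ fixed and $g$ and~$d$ as small as the theorem allows,
$p$ exceeds $\exp(c\,d^{1/12})$ for a constant $c>0$.
Consequently, these curves cannot be counted by a recursion,
a tropical correspondence, or a corrected Gromov--Witten formula
that gives a field-independent number and
holds in all characteristics larger than a polynomial in $g$ and~$d$.
The situation resembles that of Lusztig's character formula,
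which holds for large primes~\cite{AJS} but fails for exponentially large ones~\cite{W}.

Nothing of this kind occurs for $g=0$, where the space of stable maps is smooth over~$\Z$.
The mechanism is also absent for $n=2$.
In any characteristic, a family of reduced plane curves of degree~$d$ and
geometric genus~$g$ has dimension at most $3d+g-1$,
with equality only if its general member is nodal~\cite{CHT}.

The main component of the space of stable maps to~$\P^n$ is desingularized
in genus one in~\cite{VZ,HL} and in genus two in~\cite{HLN,BC}.
Our argument shows that no all-genus version of these constructions is smooth over~$\Z$.
Let $\cH_{g,d}$ be the open subscheme of the Hilbert scheme of~$\P^n_{\Z}$
parametrizing nonspecial curves.

\begin{crl}\label{res_crl}
Let $n,g,d,p$ be as in Theorem~\ref{main_thm}.
Let $\mathfrak{M}$ be a proper flat Deligne--Mumford stack over~$\Z_{(p)}$ that contains
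$\cH_{g,d}$ as a dense open substack.
Suppose the universal curve extends to a proper flat family of curves over~$\mathfrak{M}$
with a morphism to~$\P^n$.
Then the geometric special fiber of~$\mathfrak{M}$ is reducible.
In particular, $\mathfrak{M}$ is not smooth over~$\Z_{(p)}$.
\end{crl}

Theorem~\ref{main_thm} rests on two independent statements.
Proposition~\ref{tail_prp} starts with a family of smooth curves in characteristic~$p$
that do not lift to characteristic zero, and attaches to them
one tail for each excess dimension of the family.
The resulting reducible curves do lift, and they lift to nonspecial curves.
There are enough of them to meet the constraints.
Attaching tails to remove obstructions is a familiar device~\cite{HH,GHS},
and so is lifting by a dimension count, an idea usually attributed to Ekedahl.
Extra components modulo~$p$ in the closure of a Hurwitz space appear in~\cite{AO}.

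Proposition~\ref{lift_prp} supplies the curves that do not lift.
Such curves in projective spaces of unspecified dimension are provided by~\cite{V2},
and the lifting problem for space curves is discussed in~\cite{EH}.
We need curves in~$\P^3$ that have small genus and pass through many general points,
so we give a complete construction.
As in~\cite{V2}, it starts with a configuration of points and lines;
configurations of size $O(\log p)$ that force the characteristic to be~$p$
go back to~\cite{Br}.
Recovering a surface from a curve of high degree on it is the method of~\cite{FP}.
Lemma~\ref{NL_lmm} is an elementary mixed-characteristic statement in the spirit of the
results of~\cite{O} on Noether--Lefschetz loci of small codimension.

Theorem~\ref{fin_thm} is proved in Section~\ref{fin_sect}, which depends only on
Section~\ref{back_sect}.
As in~\cite{P,Z1,HL}, the limits of maps from smooth curves are controlled by
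residues of differentials.
We observe that all the differentials needed live on a single moduli space
depending only on~$g$.

Our results do not determine the numbers $E_{g,d}(\mu;0)$,
and they do not exclude formulas that use information special to characteristic zero,
such as a list of the components of the complex Hilbert scheme.
We have no upper bound for~$M(g)$, and
the constants in Theorem~\ref{main_thm} are surely far from optimal.
What is the smallest genus in which a count of nonspecial space curves
depends on the characteristic?

\section{Background}\label{back_sect}

\subsection{Notation}

Fix a prime~$p$. Let $k=\ov{\mathbb{F}}_p$ and let $\Lambda$ be the ring of Witt vectors of~$k$.
The letter~$R$ denotes the ring of integers in a finite extension~$K$ of the fraction field
of~$\Lambda$, and $\pi$ is a uniformizer of~$R$.
We enlarge~$R$ whenever convenient.
Let $\Hilb$ be the Hilbert scheme of curves in~$\P^n_\Lambda$.
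A curve in~$\P^n_k$ {\it lifts} if it is the special fiber of a flat closed subscheme
of~$\P^n_R$ for some~$R$.
Equivalently, it lies in the closure of the generic fiber of~$\Hilb$.
We use the following standard facts.

\begin{itemize}
\item[(H1)] The scheme $\cH_{g,d}$ is smooth over~$\Z$ of relative dimension $D(g,d)$.
If $d\ge g+3$, a general degree-$d$ line bundle on a smooth genus-$g$ curve is very ample.
The geometric fibers of~$\cH_{g,d}$ are then nonempty and irreducible, and
they dominate the space of pairs consisting of a curve and a line bundle.
Furthermore, every degree-$d$ map~$f$ from a smooth genus-$g$ curve with
$H^1(f^*\cO(1))=0$ is then a limit of embeddings.

\item[(H2)] If $X\subset\P^n_k$ is a connected nodal curve of arithmetic genus~$g$ and degree~$d$,
every irreducible component of~$\Hilb$ through~$X$ has Krull dimension at least
$\chi(N_X)+1=D(g,d)+1$; see \cite[Theorem~I.2.15]{Ko}.

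\item[(H3)] A proper flat family of curves with a degree-$d$ map to~$\P^n$
has a Chow form, which commutes with base change~\cite{KnM}.
It is a morphism from the base to the projective space of degree-$d$ divisors
in the Grassmannian of codimension-two subspaces.
The Chow form of a curve determines the support of its image,
and meeting a given codimension-two subspace is a hyperplane condition on it.
\end{itemize}

\subsection{Intersection Theory}

Let $X$ be an irreducible closed subset of~$\Hilb_k$, with the reduced structure,
such that $\dim X=\sum(c_l-1)$.
Let $\cC_X^N$ be the $N$-th fiber power of the universal curve over~$X$
and $\ev:\cC_X^N\to(\P^n)^N$ the evaluation map.
With $h_l$ the hyperplane class on the $l$-th factor, put
$$\lr{\mu,X}=\int_{\cC_X^N}\ev^*\big(h_1^{c_1}\cdots h_N^{c_N}\big).$$
This is the length of $\ev^{-1}(\mu_1\times\cdots\times\mu_N)$ for general~$\mu$.
It is nonnegative, and it is positive if and only if some member of~$X$
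meets a general tuple~$\mu$.
By flatness, every irreducible component of~$\cC_X^N$ dominates~$X$.
Thus, a proper closed subset of~$X$ contributes nothing.

Suppose $d\ge g+3$ and write $\cH=\cH_{g,d}$ and $D=D(g,d)$.
Let $\ov\cH$ be the schematic closure in~$\Hilb$ of the generic fiber of~$\cH_\Lambda$.
It is flat and projective over~$\Lambda$, so its special fiber has pure dimension~$D$.
By~(H1), this fiber contains $\cH_k$ as a smooth irreducible open subscheme.
Let $X_0$ be the closure of~$\cH_k$.
We call the other irreducible components $X_1,X_2,\ldots$ of the special fiber
the {\it extra components}; they are disjoint from~$\cH_k$.
Let $m_i\ge1$ be the multiplicity of~$X_i$.
Intersection numbers are constant in the flat projective family
$\cC^N_{\ov\cH}\to\Spec\Lambda$. Therefore,
\begin{equation}\label{spec_e}
E_{g,d}(\mu;0)=E_{g,d}(\mu;p)+\sum_{i\ge1}m_i\lr{\mu,X_i}.
\end{equation}

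\begin{lmm}\label{pos_lmm}
Let $X\subset\Hilb_k$ be an irreducible closed subset of dimension $(n-1)a+b$
whose general member is a reduced curve.
Suppose some member of~$X$ passes through $a$ general points.
If $\mu$ consists of $a$ points and $b$ subspaces of codimension two, then $\lr{\mu,X}>0$.
Furthermore, given any $a$ points and any $b$ subvarieties of codimension two,
some member of~$X$ meets all of them.
\end{lmm}

\pf Some component of~$\cC_X^a$ dominates~$(\P^n)^a$, and it has dimension $na+b$.
Thus, the members of~$X$ through $a$ general points include a $b$-dimensional family of reduced curves.
Distinct reduced curves have distinct Chow forms.
The closure of this family therefore has a $b$-dimensional image under~(H3),
and this image meets any $b$ hyperplanes.
This proves the first claim.
The class of a product of $a$ points and $b$ subvarieties of codimension two in~$(\P^n)^{a+b}$
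is a positive multiple of the class of $\mu_1\times\cdots\times\mu_{a+b}$.
Such a product must therefore meet the image of~$\ev$. \qed

\begin{lmm}\label{zero_lmm}
Let $X_i$ be an extra component.
If every member of~$X_i$ has the same support as a member of~$X_0$, then $\lr{\mu,X_i}=0$.
\end{lmm}

\pf Suppose $C\in X_i$ has the same support as $C'\in\cH_k$.
Then $C'\subset C$, and the two have the same Hilbert polynomial, so $C=C'$.
This is impossible, since $X_i\cap\cH_k=\emptyset$.
Thus, $\ev(\cC^N_{X_i})$ is contained in $\ev(\cC^N_{X_0-\cH_k})$,
which has dimension less than $D+N$. \qed

\section{Extra Components}\label{tail_sect}

\subsection{Summary}

The goal of this section is the following statement.

\begin{prp}\label{tail_prp}
Let $Z$ be an irreducible component of~$\Hilb$ that contains a smooth connected curve
of genus~$g_0$ and degree~$d_0$ which does not lift. If
$$g\ge g_0\qquad\hbox{and}\qquad d\ge g+2(n+2)g_0^2,$$
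then $\ov\cH_{g,d}$ has an extra component~$W$ whose general member is reduced and reducible.
If $n=3$ and some member of~$Z$ passes through $2d_0$ general points,
then some member of~$W$ passes through $2d$ general points.
\end{prp}

We first deduce Theorem~\ref{main_thm} and Corollary~\ref{res_crl}.
Proposition~\ref{lift_prp} below provides such a component~$Z$ for $n=3$,
with $g_0\le\Theta_p$ and with members through $2d_0$ general points.
A smooth curve that does not lift in~$\P^3$ does not lift in any $\P^n\supset\P^3$ either.
Indeed, the projection of a lift to~$\P^3_R$ from a complementary subspace
is a closed embedding, because it is one on the special fiber.
Thus, Proposition~\ref{tail_prp} applies for all $n,g,d$ as in Theorem~\ref{main_thm}.
By Lemma~\ref{pos_lmm}, $\lr{\mu,W}>0$ for each of the tuples~$\mu$ in the theorem.
The theorem now follows from~\eqref{spec_e}.

Let $\mathfrak{M}$ be as in Corollary~\ref{res_crl}.
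Its image under the Chow form is closed and so contains the image of~$W$.
The latter is $D$-dimensional and consists generically of reducible cycles.
Thus, the complement of~$\cH_k$ in the $D$-dimensional stack~$\mathfrak{M}_k$
has dimension~$D$, and $\mathfrak{M}_k$ is reducible.
It is connected by Zariski's connectedness theorem, and so it is not smooth.

\subsection{Attaching Tails}

Let $Y_0$ be the given curve in~$Z$.
Since $Y_0$ does not lift, $Z$ lies in the special fiber.
By~(H1), $Y_0$ is special, so $3\le g_0$ and $d_0\le2g_0-2$. Write
$$\dim Z=D(g_0,d_0)+e.$$
By~(H2), $e\ge1$.
The normal bundle of~$Y_0$ is a quotient of $\cO_{Y_0}(1)^{\oplus(n+1)}$, and thus
$$e\le h^1(N_{Y_0})\le(n+1)g_0.$$
Define the genera and degrees of $e$ tails by
$$(g_i,d_i)=(0,2g_0)\quad\hbox{for }2\le i\le e,\qquad
(g_1,d_1)=\big(g-g_0,\;d-d_0-2g_0(e-1)\big).$$
Our assumptions give
\begin{equation}\label{d1_e}
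d_1-g_1\ge2g_0^2+g_0+2\ge2g_0+3.
\end{equation}

Let $\widetilde W$ be the variety of tuples $(Y;T_1,\ldots,T_e;y_1,\ldots,y_e)$ with
$$Y\in Z,\qquad T_i\in(\cH_{g_i,d_i})_k,\qquad y_i\in Y\cap T_i.$$
The $e$-th fiber power of the universal curve over~$Z$ is irreducible.
The curves~$T_i$ through a given point form an irreducible family
of dimension $D(g_i,d_i)-(n-1)$, since $\P^n$ is homogeneous with connected stabilizer.
Thus, $\widetilde W$ is irreducible.
Since $D(g,d)=\sum_{i=0}^eD(g_i,d_i)-e(n-3)$,
$$\dim\widetilde W=D(g_0,d_0)+e+\sum_{i=1}^e\big(D(g_i,d_i)-(n-2)\big)=D.$$
Since $n\ge3$, a general point of~$\widetilde W$ has the following properties:
\begin{itemize}
\item[(a)] $X=Y\cup T_1\cup\cdots\cup T_e$ is a nodal curve whose only nodes are $y_1,\ldots,y_e$;
\item[(b)] $Y$ is smooth and lies on no component of~$\Hilb$ other than~$Z$;
\item[(c)] $H^1\big(\cO_{T_1}(1)(-2g_0y_1)\big)=0$.
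\end{itemize}
For~(a), move each $T_i$ by a general projective transformation fixing~$y_i$.
For~(c), use~(H1) and~\eqref{d1_e}: the line bundle in question is general,
and its degree is at least~$g_1$.
The curve~$X$ has arithmetic genus~$g$ and degree~$d$, and it determines the tuple
up to finitely many choices.
Let $W\subset\Hilb_k$ be the closure of the set of such curves.
It is irreducible of dimension~$D$.

Consider a deformation of~$X$ over a discrete valuation ring, of any characteristic.
Let $J\subset\{1,\ldots,e\}$ index the nodes that are smoothed.
The geometric generic fiber then consists of a smooth curve~$Y_J$,
which specializes to $Y\cup\bigcup_{i\in J}T_i$, and of smooth curves~$T_i'$ for $i\notin J$.
Each $T_i'$ specializes to~$T_i$, meets~$Y_J$, and is nonspecial by semicontinuity.

\begin{lmm}\label{nonsp_lmm}
If $J\ne\emptyset$, then $Y_J$ is nonspecial.
\end{lmm}

\pf If $1\notin J$, then $Y_J$ has genus~$g_0$ and degree greater than~$2g_0$.
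Suppose $1\in J$, and let $\mathcal{Y}$ be the closure of~$Y_J$.
Near~$y_1$ it has an equation $uv=\varpi^a$, where $\varpi$ is a uniformizer and $a\ge1$.
Thus, $aT_1$ is a Cartier divisor on~$\mathcal{Y}$.
Its line bundle is trivial on~$Y_J$ and on the other tails, and it restricts to
$\cO(y_1)$ on~$Y$ and to $\cO(-y_1)$ on~$T_1$.
Put $F=\cO(1)\otimes\cO(2g_0aT_1)$.
The restriction of~$F$ to the special fiber is filtered by the sheaves
$$\cO_{T_1}(1)(-2g_0y_1),\qquad \cO_Y(1)\big((2g_0-1)y_1\big),\qquad
\cO_{T_i}(1)(-y_i)\quad\hbox{for }i\in J-\{1\}.$$
None of them has~$H^1$, the first by~(c) and the others by degree.
Since $F$ restricts to $\cO(1)$ on~$Y_J$, the claim follows by semicontinuity. \qed

\begin{lmm}\label{clos_lmm}
The curve~$X$ lies in~$\ov\cH$.
\end{lmm}

\pf Let $B$ be an irreducible component of~$\Hilb$ through~$X$.
By~(H2), either $B$ lies in the special fiber and has dimension at least $D+1$,
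or $B$ dominates $\Spec\Lambda$ and its generic fiber has dimension at least~$D$.
Choose a deformation of~$X$ over a discrete valuation ring
whose generic point maps to the generic point of~$B$, and define~$J$ as above.

Suppose $J=\emptyset$. Then $Y_J$ specializes to~$Y$, and so lies in~$Z$ by~(b).
Thus, $B$ lies in the special fiber and $\dim B\le\dim\widetilde W=D$, which is impossible.

Suppose $J\ne\emptyset$. By Lemma~\ref{nonsp_lmm}, all components of the generic curve are nonspecial.
Let $g_J$ and $d_J$ be the genus and degree of~$Y_J$.
Over any field, the curves of this shape form a family of dimension at most
$$D(g_J,d_J)+\sum_{i\notin J}\big(D(g_i,d_i)-(n-2)\big)=D-\big(e-|J|\big).$$
It follows that $B$ dominates $\Spec\Lambda$ and that $|J|=e$.
The generic point of~$B$ is thus a nonspecial smooth curve in characteristic zero. \qed

By Lemma~\ref{clos_lmm}, $W$ is a $D$-dimensional irreducible subset of the special fiber of~$\ov\cH$.
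Its general member is reducible, so it is an extra component.

It remains to prove the last claim of Proposition~\ref{tail_prp}.
Let $n=3$, and divide $2d$ general points into groups of $2d_0,2d_1,\ldots,2d_e$ points.
By \cite[Theorem~1.2]{LV}, in any characteristic
there is a nonspecial space curve of genus~$g'$ and degree $d'\ge g'+4$
through $2d'$ general points.
Choose such a curve~$T_i$ through the $i$-th group for each $i\ge1$.
Since $\dim Z=4d_0+e$, Lemma~\ref{pos_lmm} provides $Y\in Z$ that passes through
the remaining $2d_0$ points and meets $T_1,\ldots,T_e$.
We obtain a point of~$\widetilde W$, which is a limit of general points of~$\widetilde W$.
The corresponding limit in~$W$ has support $Y\cup T_1\cup\cdots\cup T_e$
and so contains all $2d$ points.
This proves the proposition.

\medskip\noindent{\it Remark:}
The argument also applies over~$\mathbb{C}$, with one more tail.
Let $Z$ be any component of the complex Hilbert scheme whose general member is a smooth special curve,
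and let $e\ge0$ be its excess dimension.
Attaching $e+1$ tails of large degree gives a family of dimension $D-1$.
The dimension count of Lemma~\ref{clos_lmm} shows that it is a divisor in the closure of~$\cH_{g,d}$.
Thus, every such component occurs in a codimension-one degeneration of nonspecial curves.

\section{Space Curves that Do Not Lift}\label{lift_sect}

\subsection{Summary}

Throughout this section $n=3$. We establish

\begin{prp}\label{lift_prp}
There is an irreducible component~$Z$ of~$\Hilb$ that contains a smooth connected curve
of genus $g_0\le\Theta_p$ which does not lift.
If $d_0$ is the degree of this curve, some member of~$Z$ passes through $2d_0$ general points.
\end{prp}

We first construct two unions of disjoint lines, $A$ and~$B$, whose incidences cannot be lifted.
We then place them on a smooth surface~$S$ of high degree~$s$.
A lift of a curve in the linear system $|2sH+A-B|$, where $H$ is the plane class,
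produces a lift of~$S$ and of $\cO_S(A-B)$.
By Lemma~\ref{NL_lmm}, it then produces a lift of all the lines.

\subsection{Configurations of Lines}

Choose integers $1=x_0,x_1,\ldots,x_t=p$ such that
$$x_{i+1}=x_i+y_i,\qquad y_i\in\{1,x_i\},\qquad 1\le t\le2\log_2p;$$
the binary expansion of~$p$ provides them.
Let $\Sigma\subset\mathbb{F}_p$ be the set of their residues.
Consider the following configuration in~$\P^2_k$.
Its lines are the line at infinity and the lines
$$x=a,\qquad y=a,\qquad x+y=a\qquad(a\in\Sigma).$$
Its points are the three points at infinity of these lines,
the points $(a,0)$ and $(0,a)$ with $a\in\Sigma$, and the points $(x_i,y_i)$ with $i<t$.
There are at most $3t+4$ lines, $3t+4$ points, and $12t+9$ incidences.

\begin{lmm}\label{plane_lmm}
These points and lines do not lift to~$\P^2_R$ with all incidences preserved.
\end{lmm}

\pf Suppose they do.
After a change of coordinates over~$R$, we can assume that the three points at infinity
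and the origin lift to the points with the same coordinates.
The lifted affine lines are then $x=\xi(a)$, $y=\eta(a)$, and $x+y=\zeta(a)$,
for functions $\xi,\eta,\zeta:\Sigma\to R$ that vanish at~$0$.
The incidences at $(a,0)$ and $(0,a)$ give $\xi=\zeta=\eta$.
Those at $(x_i,y_i)$ give $\zeta(x_{i+1})=\zeta(x_i)+\zeta(y_i)$.
By induction, $\zeta(x_i)=x_i\zeta(1)$, and so $p\,\zeta(1)=\zeta(0)=0$.
However, $\zeta(1)$ is a unit, because the lines $x+y=0$ and $x+y=1$ are distinct modulo~$\pi$. \qed

\begin{lmm}\label{lines_lmm}
There are curves $A,B\subset\P^3_k$ without common components,
which are disjoint unions of $\alpha$ and~$\beta$ lines and meet in $\nu$ points, such that
$$\alpha+\beta+\nu\le122\log_2p$$
and the $\alpha+\beta$ lines do not lift to~$\P^3_R$ with all incidences preserved.
\end{lmm}

\pf Choose general affine coordinates $(u,v)$ on~$\P^2_k$.
The points of our configuration then have distinct $u$-coordinates and distinct $v$-coordinates,
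and each of its lines~$\lambda$ has an equation $v=m_\lambda u+c_\lambda$ with $m_\lambda\ne0$.
Write $k^4=U\oplus V$ with $U=V=k^2$.
Let $A$ consist of $\P U$, $\P V$, and the projectivized graphs~$a_\lambda$ of the maps
$$\Phi_\lambda=\tau_\lambda\begin{pmatrix}m_\lambda&c_\lambda\\0&1\end{pmatrix}:U\lra V,$$
where the scalars $\tau_\lambda\in k^*$ are general.
These lines are disjoint, since
$$\det(\Phi_\lambda-\Phi_{\lambda'})
=(\tau_\lambda m_\lambda-\tau_{\lambda'}m_{\lambda'})(\tau_\lambda-\tau_{\lambda'})\ne0.$$
For a point $q=(u,v)$ of the configuration, let $b_q$ be the line joining
$[u:1]\in\P U$ and $[v:1]\in\P V$.
Let $b_\infty$ join $[1:0]\in\P U$ and $[1:0]\in\P V$.
These lines are also disjoint; let $B$ be their union.
The line~$b_\infty$ meets every~$a_\lambda$, and $b_q$ meets~$a_\lambda$ if and only if $q\in\lambda$.
Thus,
$$\alpha\le3t+6,\qquad\beta\le3t+5,\qquad
\nu\le(12t+9)+(3t+4)+2(3t+5).$$
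The sum of these bounds is $27t+34\le61t$.

Suppose the lines lift with their incidences.
The lifts of $\P U$ and $\P V$ split~$R^4$ into two free summands.
The lift of~$a_\lambda$ is the graph of an isomorphism between them,
and the lift of each line of~$B$ is spanned by one vector from each summand.
Lift the bases of $U$ and~$V$ so that their first vectors span the lift of~$b_\infty$.
The lifted isomorphisms are then upper triangular.
They define lifts of $m_\lambda$ and~$c_\lambda$,
while the lifts of the lines~$b_q$ define lifts of the points~$q$.
The incidences say that $v=m_\lambda u+c_\lambda$ in~$R$ whenever $q\in\lambda$.
This contradicts Lemma~\ref{plane_lmm}. \qed

\subsection{Divisors on a Surface of High Degree}

With $A$ and~$B$ as in Lemma~\ref{lines_lmm}, put
$$r=\alpha+\beta,\qquad j=r+\nu,\qquad s=17j^2,\qquad P(l)=\binom{l+3}{3}.$$
The ideal sheaf of a union of $m$ lines is $m$-regular~\cite{DS}.
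In particular, $I_B(\beta)$ is globally generated, and
$$H^1(I_B(l))=0,\qquad h^0(I_B(l))=P(l)-\beta(l+1)\qquad\hbox{if }l\ge\beta-1.$$
The same holds for~$A$ with $\alpha$ in place of~$\beta$.

A general degree-$s$ surface~$S$ containing $A\cup B$ is smooth.
Away from $A\cup B$ this is Bertini's theorem, as $s>r$ and so the linear system is very ample there.
Being singular at a given point of $A\cup B$ imposes two conditions on~$S$,
except at the finitely many nodes, where it imposes one.
On any such smooth surface, $K_S=(s-4)H$, every line has self-intersection $2-s$, and $A\cdot B=\nu$.
Let $L=\cO_S(A-B)$.

\begin{lmm}\label{NL_lmm}
Suppose $S$ lifts to a surface $\cS\subset\P^3_R$ and $L$ lifts to a line bundle~$\cL$ on~$\cS$.
Then $A$ and~$B$ lift to relative divisors on~$\cS$.
\end{lmm}

\pf (1) If $l<s-2$, then $L(l)$ has negative degree on each line of~$A$.
Removing this fixed part identifies
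\begin{equation}\label{sec_e}
H^0\big(S,L(l)\big)=H^0\big(S,\cO_S(lH-B)\big)=H^0\big(\P^3,I_B(l)\big)\qquad\hbox{for }l<s-2.
\end{equation}
Put $j'=s-4-j$.
The bundle $L^{-1}(j')$ has negative degree on each line of~$B$, and so
$$h^2\big(L(j)\big)=h^0\big(L^{-1}(j')\big)=h^0\big(I_A(j')\big)=P(j')-\alpha(j'+1).$$
Since $L^2=(2-s)r-2\nu$ and $L\cdot H=\alpha-\beta$, Riemann--Roch gives
$$\chi\big(L(j)\big)=P(j)+P(j')-\alpha(j'+1)-\beta(j+1)-\nu.$$
By semicontinuity,
$$h^0\big(\cL_K(j)\big)\ge\chi\big(L(j)\big)-h^2\big(L(j)\big)=h^0\big(I_B(j)\big)-\nu.$$
Thus, the sections of $L(j)$ that lift to~$\cS$ form a subspace
$V\subset H^0(I_B(j))$ of codimension at most~$\nu$.

(2) The subsystem of $|jH-B|$ defined by~$V$ has no fixed curve.
Indeed, let $\Gamma\subset S$ be an irreducible curve.
Choose a section~$\phi$ of $\cO_S(\beta H-B)$ that does not vanish identically on~$\Gamma$.
The restrictions to~$\Gamma$ of the products of~$\phi$ with forms of degree $j-\beta$
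span a space of dimension at least $j-\beta+1>\nu$.
Hence, some element of~$V$ does not vanish identically on~$\Gamma$.

We can therefore choose forms $f,f'\in V$ such that the common part of
their divisors on~$S$ is exactly~$B$.
These forms are coprime, since a common factor would cut out a divisor of degree
at least $s>\beta$.
Let $\sigma,\sigma'\in H^0(\cS,\cL(j))$ lift the corresponding sections of~$L(j)$.
On~$S$ their divisors are $A-B+\dv f$ and $A-B+\dv f'$,
and the common part of these two divisors is exactly~$A$.

(3) Since $(5/4)^3<2$ and $5j<s-2$, \eqref{sec_e} gives
$$2P(4j)>P(5j)\ge h^0\big(\cL_K(5j)\big).$$
Thus, there is a nontrivial relation $G\sigma=G'\sigma'$
with forms $G,G'$ over~$K$ of degree~$4j$.
Dividing by a common factor and rescaling, we can assume that $G$ and~$G'$ are coprime,
have degree $i\le4j$ and coefficients in~$R$, and are not both divisible by~$\pi$.
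Their reductions satisfy $\ov Gf=\ov G'f'$ on~$S$.
Since $i+j<s$, this is an identity of polynomials. Therefore,
\begin{equation}\label{red_e}
\ov G=wf',\qquad\ov G'=wf
\end{equation}
for a nonzero form~$w$ of degree $i-j\ge0$.

(4) The scheme~$\cS$ is regular, and the divisors of $\sigma,\sigma',G,G'$ on it are flat over~$R$.
Let $\cA$ be the common part of $\dv\sigma$ and $\dv\sigma'$.
By the relation $G\sigma=G'\sigma'$, the divisor
$$\cB=\dv G'-(\dv\sigma-\cA)=\dv G-(\dv\sigma'-\cA)$$
is effective, and it is contained in both $\dv G$ and $\dv G'$.
Its generic fiber thus lies in the complete intersection curve $G=G'=0$, and so $\deg\cB\le16j^2$.
Taking degrees in the definition of~$\cB$, we find that
$$(i-j)s=\alpha-\beta-\deg\cA+\deg\cB\le\alpha+16j^2<s.$$
Hence, $i=j$ and $w$ is a constant.
By~(2) and~\eqref{red_e}, the special fibers satisfy
$$\cA_k\le A,\qquad\cB_k\le B,\qquad\cA_k-\cB_k=A-B.$$
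Since $A$ and $B$ have no common component, $\cA_k=A$ and $\cB_k=B$. \qed

\begin{crl}\label{lift_crl}
The linear system $|2sH+A-B|$ on~$S$ is very ample, and none of its members lifts.
\end{crl}

\pf The divisor $A+(s-2)H$ is base-point free,
since it is trivial on~$A$ and $H^1(\cO_S(s-2))=0$.
The divisor $\beta H-B$ is also base-point free.
Adding $(s+2-\beta)H$ to their sum proves the first claim.

Let $C$ be a member of the linear system. By Serre duality,
$$H^1\big(I_C(s)\big)=H^1\big(\cO_S(sH-C)\big)=H^1\big(L(2s-4)\big)^*.$$
The last group vanishes by the exact sequence
$$0\lra\cO_S\big((2s-4)H-B\big)\lra L(2s-4)\lra L(2s-4)|_A\lra0.$$
Indeed, the first term has $H^1$ equal to $H^1(I_B(2s-4))=0$,
and the last has degree at least $s-2-\beta\ge0$ on each line.
Thus, if $C$ lifts to $\cC\subset\P^3_R$, the equation of~$S$ lifts to a form vanishing on~$\cC$.
This form defines a smooth surface~$\cS$ over~$R$, and $\cO_{\cS}(\cC)(-2s)$ lifts~$L$.
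By Lemma~\ref{NL_lmm}, $A$ and~$B$ lift to~$\cS$.
Since $R$ is complete, these lifts are disjoint unions of lines over~$R$.
Intersection numbers are the same on the two fibers of~$\cS$, so all incidences are preserved.
This contradicts Lemma~\ref{lines_lmm}. \qed

We now prove Proposition~\ref{lift_prp}.
A general member~$C$ of $|2sH+A-B|$ is smooth and connected.
Its degree and genus are given by
$$d_0=2s^2+\alpha-\beta\le3s^2,\qquad
2g_0-2=2s^2(3s-4)+(5s-4)(\alpha-\beta)+L^2.$$
It follows that
$$g_0\le3s^3<(5j)^6\le(610\log_2p)^6<\Theta_p.$$
Since $C-(s-1)H$ is linearly equivalent to an effective divisor and $s\ge68$,
$$h^0\big(I_{A\cup B}(s)\big)\ge P(s)-r(s+1)>\frac{s^3}{6},\qquad
h^0\big(\cO_S(C)\big)\ge P(s-1)>\frac{s^3}{6},\qquad\frac{s^3}{6}>2d_0+1.$$
If a linear system has dimension at least~$a$ and its general member is smooth and irreducible,
then $a$ general points lie on a smooth member.
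We apply this first to the surfaces~$S$ and then to the curves~$C$ on each of them.
It shows that the $2d_0$-tuples of points lying on such smooth curves~$C$
are dense in~$(\P^3)^{2d_0}$.
Only finitely many components of~$\Hilb$ contain these curves,
and so one of them has a member through $2d_0$ general points.
We take this component for~$Z$.

\section{Comparison in Large Characteristic}\label{fin_sect}

\subsection{Summary}

We derive Theorem~\ref{fin_thm} from the following statement.

\begin{prp}\label{fin_prp}
For every~$g$ there is a positive integer $M(g)$ with the following property.
Suppose $p\nmid M(g)$ and $\cX\to\Spec R$ is a family of nodal genus-$g$ curves
with smooth generic fiber.
Let $f:\cX\to\P^n_R$ be a morphism such that $f^*\cO(1)$ has no $H^1$ on the generic fiber.
Then the special fiber $(\cX_k,f_k)$ is also the special fiber of a family
$(\cX',f')$ over~$k[[z]]$ with smooth generic fiber, on which $f'^*\cO(1)$ has no~$H^1$.
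\end{prp}

Suppose $p\nmid M(g)$, and let $C$ be a closed point of the special fiber of~$\ov\cH$.
It is the specialization of a nonspecial curve over some~$K$.
By stable reduction for maps~\cite{AO}, after enlarging~$R$ this curve extends to
a family $(\cX,f)$ as in the proposition.
By~(H3), $C$ and $(\cX_k,f_k)$ have the same Chow form.
The Chow forms of the members of~$X_0$ form a closed set.
By~(H1), this set contains the Chow form of the generic fiber of $(\cX',f')$,
and hence that of its special fiber.
Thus, $C$ has the same support as a member of~$X_0$.
Theorem~\ref{fin_thm} now follows from Lemma~\ref{zero_lmm} and~\eqref{spec_e}.

To prove the proposition, we write $f^*\cO(1)$ as a difference of two divisors,
with the negative part of bounded degree.
The sections that extend off the special fiber are then determined by
the values of a bounded number of differentials at an unbounded number of points.
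We reproduce the limits of these values in characteristic~$p$.

\subsection{Line Bundles and Residues}

\begin{lmm}\label{div_lmm}
There is an integer $\kappa=\kappa(g)\ge3$ such that, for all $p$ and $(\cX,f)$ as above,
$$f^*\cO(1)\approx\cO_{\cX}(x_1+\cdots+x_m-y_1-\cdots-y_\kappa)$$
for some $m$ and some disjoint sections $x_l,y_l$ through smooth points of~$\cX_k$.
\end{lmm}

\pf Choose three disjoint sections through smooth points, and
let $\cX\to\cX^{\rm st}$ be the stabilization of the resulting pointed curve.
Let $\omega'$ be the dualizing sheaf of~$\cX^{\rm st}$ twisted by the three sections.
Choose a sum~$\Delta$ of disjoint sections through smooth points
that has the same degree as $f^*\cO(1)$ on every component of~$\cX_k$.
Then $f^*\cO(1)(-\Delta)$ has degree zero on every component, and so
it is the pullback of a line bundle~$F$ on~$\cX^{\rm st}$.

Stable three-pointed genus-$g$ curves with a line bundle of multidegree zero
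form a family of finite type over~$\Z$.
Thus, there is $b\ge3$, depending only on~$g$, such that $\omega'^{\otimes b}$
and $F\otimes\omega'^{\otimes b}$ are very ample and have no~$H^1$ on the special fiber.
General sections of these two bundles on the special fiber have disjoint reduced zero divisors,
which avoid the nodes, $\Delta$, and the images of the contracted components.
These sections lift over~$R$, and the zero divisors of the lifts are sums of disjoint sections.
Take the first divisor for $\sum y_l$, so that $\kappa=b(2g+1)$,
and the sum of~$\Delta$ and the second divisor for $\sum x_l$. \qed

We mark the points $x_l$ and~$y_l$, along with enough further sections to make~$\cX$ stable.
Put $\cL=\cO(\sum x_l-\sum y_l)$ and $q=g+\kappa-1$.
Trivialize the cotangent lines at the points~$x_l$.
Taking polar parts defines a map
$$H^0(\cX,\cL)\lra R^m.$$
The analogous map on the special fiber is injective, because
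a regular function on~$\cX_k$ that vanishes at~$y_1$ is zero.
Thus, the displayed map is injective and has saturated image.

On the generic fiber, the space $H^0(\omega(\sum y_l))$ has dimension~$q$.
By Serre duality, a vector $v\in K^m$ is the polar part of a section of~$\cL_K$ if and only if
$\sum v_l\eta(x_l)=0$ for every~$\eta$ in this space.
The corresponding $q\times m$ matrix has rank~$q$ if and only if $H^1(\cL_K)=0$, as we assume.
Reorder the points~$x_l$ so that the first maximal minor has the smallest valuation.
For $i\le q$, let $\eta_i$ be the differential, unique up to a scalar,
that vanishes at all of $x_1,\ldots,x_q$ except~$x_i$. Then
\begin{equation}\label{eil_e}
e_{il}\equiv\frac{\eta_i(x_l)}{\eta_i(x_i)}\in R\qquad\hbox{for }i\le q<l\le m.
\end{equation}
By saturation, a section of~$\cL_k$ extends to~$\cX$ if and only if its polar part~$v$ satisfies
\begin{equation}\label{res_e}
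v_i+\sum_{l>q}\ov e_{il}\,v_l=0\qquad\hbox{for all }i\le q,
\end{equation}
where $\ov e_{il}\in k$ is the residue class of~$e_{il}$.

The same description applies to a smoothing over~$k[[z]]$,
provided the $\eta_i$ form a basis on its generic fiber and the $e_{il}$ lie in~$k[[z]]$.
It is thus enough to find such a smoothing of the pointed curve~$\cX_k$
with the same residues~$\ov e_{il}$.
The $n+1$ sections defining~$f_k$ then extend to it and define~$f'$.

\subsection{Limits over a Toroidal Base}

We first choose~$M(g)$.
At the generic point of the moduli space $\cM_{g,\kappa+q}$ over~$\mathbb{Q}$,
with marked points $y_1,\ldots,y_\kappa,x_1,\ldots,x_q$,
the differentials $\eta_1,\ldots,\eta_q$ are defined up to scalars and $\eta_i(x_i)\ne0$.
After a finite extension of the function field, we can mark all their remaining zeros.
Let $u$ be the number of new marked points.
By resolution of singularities, there are a smooth projective variety~$B_0$ over~$\mathbb{Q}$,
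a dense open subset~$U_0$ with simple normal crossings complement, and a morphism
$$B_0\lra\ov\cM_{g,\kappa+q+u}$$
with the following properties.
The composite to $\ov\cM_{g,\kappa+q}$ is dominant, and the curves over~$U_0$ are smooth.
Over~$U_0$, each $\eta_i$ is a section of $\omega(\sum y_l)$ whose divisor is
a fixed combination of the marked sections not involving~$x_i$.

Choose $M=M(g)$ so that all of this extends over~$\Z[1/M]$,
with $B_0$ smooth and projective and $B_0-U_0$ a relative simple normal crossings divisor.
This choice does not involve $n$, $d$, or~$m$.

Let $m'$ be the number of marked points of~$\cX$ other than
$y_1,\ldots,y_\kappa,x_1,\ldots,x_q$. Put
$$B=B_0\times_{\ov\cM_{g,\kappa+q+u}}\ov\cM_{g,\kappa+q+u+m'},$$
and let $U\subset B$ be the locus over~$U_0$ where the pointed curve is smooth.
Forgetting the $u$ new points gives a morphism
\begin{equation}\label{forg_e}
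B\lra\ov\cM_{g,\kappa+q+m'},
\end{equation}
which is dominant in characteristic zero.
Each $e_{il}$ is a section over~$U$ of a line bundle pulled back by~\eqref{forg_e},
namely the ratio of the cotangent lines at $x_l$ and~$x_i$.
It vanishes nowhere on~$U$, in any characteristic not dividing~$M$,
because $x_l$ is distinct from all zeros of~$\eta_i$ there.

The scheme~$B$ is obtained from~$B_0$ by passing $m'$ times to the total space
of a family of pointed nodal curves that is smooth over the interior of the base.
Near a node, such a total space has an equation $v_1v_2=a$, where $a$ is a unit times a monomial.
By induction, $(B,U)$ is toroidal over~$\Z[1/M]$.
This means that \'etale locally $B$ is smooth over $\Spec\Z[1/M][Q]$ for a toric monoid~$Q$,
with $U$ the preimage of the torus.
On such a scheme, a function invertible on~$U$ is locally a unit times a Laurent monomial
$\chi^a$ with $a\in Q^{\rm gp}$; see \cite[Theorem~11.6]{Ka}.

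\begin{lmm}\label{arc_lmm}
Suppose $p\nmid M$ and $\rho:\Spec R\to B$ maps the generic point into~$U$.
Then there is $\rho':\Spec k[[z]]\to B$ with the same closed point as~$\rho$,
which maps the generic point into~$U$ and has the following property.
If $\phi$ is an invertible function on the intersection of~$U$ with a neighborhood of
this closed point and $\rho^*\phi\in R$,
then $\rho'^*\phi\in k[[z]]$ and the two have the same residue.
\end{lmm}

\pf Since $R$ is complete and $k$ is algebraically closed, $\rho$ factors through a chart as above.
For $a\in Q$, write $\rho^*\chi^a=\epsilon(a)\pi^{\nu(a)}$ with $\epsilon(a)\in R^*$.
The assignment
$$\chi^a\longmapsto\ov{\epsilon(a)}\,z^{\nu(a)}$$
is multiplicative. It defines a $k[[z]]$-point of $\Spec\Z[1/M][Q]$ with the same closed point
as~$\rho$ and with generic point in the torus.
By smoothness, it lifts to a point~$\rho'$ of the chart through the closed point of~$\rho$.
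Every unit times a Laurent monomial has the same order and the same leading coefficient
along $\rho$ and~$\rho'$. \qed

We can now complete the proof of Proposition~\ref{fin_prp}.
The pointed curve~$\cX$ is an $R$-point of the smooth stack $\ov\cM_{g,\kappa+q+m'}$.
Replacing it by a point congruent to it modulo a high power of~$\pi$
changes neither the special fiber nor, by continuity, \eqref{eil_e} and the residues~$\ov e_{il}$.
Such points are Zariski dense in the generic fiber of the stack.
We can therefore assume that $\cX_K$ lies in the image of~$U$.
After enlarging~$R$, the properness of~$B$ lifts $\cX$ to a morphism
$\rho:\Spec R\to B$ with generic point in~$U$.

Let $\rho'$ be as in Lemma~\ref{arc_lmm}, and let $\cX'$ be the pointed curve over~$k[[z]]$
obtained from it by~\eqref{forg_e}.
It has special fiber~$\cX_k$ and a smooth generic fiber.
On the latter, the matrix $(\eta_i(x_l))_{i,l\le q}$ is diagonal and invertible.
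Thus, the~$\eta_i$ form a basis of $H^0(\omega(\sum y_l))$,
and $\cO(\sum x_l-\sum y_l)$ has no~$H^1$.
Trivialize the cotangent lines near the common closed point of $\rho$ and~$\rho'$.
By Lemma~\ref{arc_lmm}, the functions~$e_{il}$ are integral along~$\rho'$
and have the same residues as along~$\rho$.
The equations~\eqref{res_e} are therefore the same for $\cX'$ as for~$\cX$,
and so $f_k$ extends to~$\cX'$.

\end{document}
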